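\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\newcommand{\Vol}{\mathrm{Vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{Im}

\title[The conformal Dirac spectrum in arbitrary genus]{The conformal spectrum of the Dirac operator on spin surfaces of arbitrary genus}
\author{Claude}
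\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every closed spin surface the infimum of $\lambda_{2k}^2\Vol$ over a conformal class equals $4\pi k-a$ for all large $k$. Here $\lambda_{2k}$ is the $2k$-th positive Dirac eigenvalue and the constant $a\geqslant0$ does not depend on $k$. Only finitely many of these infima are attained. We bound $a$ linearly by the genus and the moduli of the thin collars on which the spin structure is non-bounding, and show that both terms are needed. The main step is an upper bound of Weyl type which holds uniformly for all conformally critical metrics.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

\subsection{Overview of the conformal Dirac spectrum.}

Let $(M,g,\sigma)$ be a closed connected spin surface. We list the positive eigenvalues $\lambda_1(D_g)\leqslant\lambda_2(D_g)\leqslant\ldots$ of its Dirac operator with their complex multiplicities. The conformal spectrum is the sequence
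\[
\Lambda_k=\Lambda_k(M,[g],\sigma)\df\inf_{\tilde g\in[g]}\lambda_k(D_{\tilde g})\Vol(M,\tilde g)^{1/2}.
\]
All multiplicities are even, so $\Lambda_{2k-1}=\Lambda_{2k}$.

Most earlier work concerns the first term. It is positive by results of Lott~\cite{Lott} and Ammann~\cite{Am03}, and B\"ar~\cite{Bar92} showed that $\Lambda_1^2=4\pi$ on the sphere. Ammann~\cite{Am09} proved that a minimizer exists when $\Lambda_1^2<4\pi$. Karpukhin, M\'etras and Polterovich~\cite{KMP} related critical metrics to harmonic maps into complex projective spaces and computed $\Lambda_1$ on certain long tori.

Higher eigenvalues were treated by Martynyuk~\cite{Mar}. He extended Ammann's existence criterion to every index, proved that $\Lambda_{2k}^2\leqslant4\pi k$ on every surface, and showed that equality holds on the sphere. The last result uses the quantization of the area of minimal two-spheres in $\mathbb{CP}^m$. Quantization also underlies the computation of the conformal Laplace spectrum of the sphere~\cite{KNPP} and of the projective plane~\cite{Kar}. It fails in positive genus, as flat tori show.

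This leaves two basic questions for a general surface. Does $\Lambda_{2k}$ grow at the same rate as on the sphere? Can infinitely many of these infima be attained? Humbert, Petrides and Premoselli~\cite{HPP} recently raised the corresponding questions for the conformal Laplacian in dimension at least three. Our first theorem answers both for the Dirac operator on surfaces, and determines all but finitely many conformal eigenvalues up to one constant.

\begin{theorem}\label{thm:main}
Let $(M,g,\sigma)$ be a closed connected spin surface. There exist a number $a=a(M,[g],\sigma)\geqslant0$ and an integer $k_0$ such that
\[
\lambda_{2k}(D_{\tilde g})^2\,\Vol(M,\tilde g)\geqslant4\pi k-a\qquad\text{for all }\tilde g\in[g]\text{ and all }k\geqslant1,
\]
and
\[
\Lambda_{2k}(M,[g],\sigma)^2=4\pi k-a\qquad\text{for all }k\geqslant k_0.
\]
For $k>k_0$ the infimum $\Lambda_{2k}(M,[g],\sigma)$ is not attained, even by a generalized metric.
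\end{theorem}

Thus, beyond the index $2k_0$, the optimal way to gain two more eigenvalues is to attach one more round sphere. We call $a$ the \emph{defect}.

The second theorem describes the size of the defect on the whole moduli space. A spin structure on an annulus is \emph{bounding} if it is induced by an embedding into $\C$, and \emph{non-bounding} otherwise. If $M$ has genus at least $2$, we put
\[
R\df\sum_c\frac{\pi}{\mathrm{length}(c)}.
\]
The sum runs over the simple closed geodesics of the hyperbolic metric in $[g]$ which have length at most $1$ and near which $\sigma$ is non-bounding.

\begin{theorem}\label{thm:defect}
There is an absolute constant $C$ such that, on every closed connected spin surface of genus $\gamma\geqslant2$,
\[
R-C\gamma\leqslant a(M,[g],\sigma)\leqslant C(\gamma+R).
\]
In particular, $\lambda_{2k}(D_g)^2\,\Vol(M,g)\geqslant4\pi k-C(\gamma+R)$ for all $k$.
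\end{theorem}

This is a Dirac counterpart, with the sharp coefficient of $k$, of the bounds of Korevaar~\cite{Kor} and Hassannezhad~\cite{Has} for the Laplacian. In fixed genus, the defect tends to infinity exactly when a non-bounding geodesic is pinched. The same distinction between the two kinds of necks governs the limits of $\Lambda_1$ on tori~\cite{AH} and the Dirac spectrum of hyperbolic cusps~\cite{Bar00}. The linear dependence on $\gamma$ cannot be improved, see Remark~\ref{rem:genus}.

Both theorems come from an estimate for critical metrics. The optimal constant in Theorem~\ref{thm:main} corresponds to twice as many eigenvalues as Weyl's law predicts. We show that critical metrics obey the upper bound with Weyl's own constant, however concentrated they are.

\begin{theorem}\label{thm:weyl}
Let $(M,g,\sigma)$ be a closed connected spin surface and let $\eps>0$. There is a constant $C=C(M,[g],\eps)$ with the following property. Suppose that $\lambda>0$ and that smooth spinor fields $\varphi_1,\ldots,\varphi_d$ satisfy
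\[
D_g\varphi_i=\lambda\beta\varphi_i,\qquad\beta=\sum_{i=1}^d|\varphi_i|_g^2\not\equiv0.
\]
Then the number of Dirac eigenvalues of $\beta^2g$ in $(0,\lambda]$ is at most
\[
(1+\eps)\frac{\lambda^2\Vol(M,\beta^2g)}{4\pi}+C.
\]
\end{theorem}

\begin{remark}
We do not compute the value of $a$. One step of the proof uses compactness, so the constants in our upper bounds are not explicit. The methods are two-dimensional and do not address the conformal spectrum of $\mathbb{S}^n$ for $n\geqslant3$, which is also left open in~\cite{Mar}.
\end{remark}

The proof has two main parts. First, we count the eigenvalues of a critical metric on a disc, with a local boundary condition, by the eigenphases of a unitary holonomy. Tang and Wang~\cite{TW} used a count of this kind to prove P\'olya's inequality on simply connected flat domains; see also~\cite{Baur}. Our connection comes from the flat connections associated with a harmonic map~\cite{Uhl}, with the spectral parameter replaced by the unilateral shift.

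Second, we remove the boundary condition. A cut-off argument does not suffice here: in a concentrated metric almost all the eigenvalues may lie arbitrarily close to $\lambda$, and a tiny perturbation could change their number completely. We prove that only a negligible proportion of them can feel the boundary. This is a local and stable substitute for the multiplicity bound given by the quaternionic Pl\"ucker formula of Ferus, Leschke, Pedit and Pinkall~\cite{FLPP}. Its proof uses the matrix of Weierstrass integrals that appears in the Moutard transformation~\cite{Tai}.

\subsection{Organization of the article.}
Section~\ref{sec:aux} contains estimates for the Cauchy transform, a localization formula and two subharmonicity statements. Section~\ref{sec:dim} proves the dimension bound which controls the influence of the boundary. Section~\ref{sec:disc} contains the holonomy argument. These are combined in Section~\ref{sec:count}, where we prove Theorem~\ref{thm:weyl}. Theorems~\ref{thm:main} and~\ref{thm:defect} are deduced in Section~\ref{sec:app}.

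\subsection{Notations.}
We write $\D_r=\{|z|<r\}$, $\D=\D_1$ and $\Gamma_r=\partial\D_r$. For a circle $\Gamma$, we denote its length measure by $\delta_\Gamma$ and the norm of $L^2(\Gamma)$ by $\|\cdot\|_\Gamma$. All dimensions are complex. The singular values of an operator are $s_1\geqslant s_2\geqslant\ldots$, and $\|\cdot\|_1$ is the trace norm. The inner product of two vectors is written $x^*y$.

The index $\ind q$ of a Hermitian form is the largest dimension of a subspace on which $q$ is negative definite. It is subadditive and does not increase under pullback by a linear map.

\subsection{Setting for the problem.}
In a holomorphic coordinate, a spinor field has the form $\varphi=(u_1\sqrt{dz},u_2\sqrt{d\bar z})$, see~\cite{KMP}. If $g=e^{2\omega}|dz|^2$, then $|\varphi|_g^2=e^{-\omega}|u|^2$, and the equation $D_g\varphi=\lambda\beta\varphi$ reads
\begin{equation}\label{eq:dirac}
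\db u_1=-Uu_2,\qquad\partial u_2=Uu_1,
\end{equation}
with $U=\frac12\lambda\beta e^\omega$. A \emph{potential} is a non-negative density $U|dz|$, and a pair $u$ satisfying~\eqref{eq:dirac} is a \emph{solution for $U$}. The antilinear map $Ju\df(\bar u_2,-\bar u_1)$ preserves solutions and their pointwise norms. The \emph{energy} of $U$ on a set $X$ is
\[
E(U;X)\df\frac1\pi\int_XU^2\,dx\,dy,
\]
and $E(U)$ is the total energy. For a smooth potential on $M$ which is positive almost everywhere, we put
\[
N(U)\df\sum_{0<s\leqslant1}\dim\{\text{solutions for }sU\text{ on }M\}.
\]
If $U=\frac12\lambda\beta e^\omega$, then $N(U)$ is the number of eigenvalues of $\beta^2g$ in $(0,\lambda]$, and $4\pi E(U)=\lambda^2\Vol(M,\beta^2g)$.

\begin{definition}
A smooth potential $U\not\equiv0$ is \emph{critical} on a connected open set if $U=\sum_{i=1}^d|u^i|^2$ there, where $u^1,\ldots,u^d$ are solutions for $U$.
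\end{definition}

A critical potential is positive almost everywhere, for instance by Lemma~\ref{lem:sub} below.

A \emph{generalized metric} is a tensor $\beta^2g$ with $0\leqslant\beta\in L^2(M)$ and $\beta\not\equiv0$. Its eigenvalues $\lambda_k(\beta)$ are defined in~\cite{Mar}, and $\Lambda_k$ is \emph{attained} if $\Lambda_k=\lambda_k(\beta)\|\beta\|_{L^2}$ for some such $\beta$. We set $\Lambda_0=0$ and use the following results.

\begin{theorem}[Martynyuk~\cite{Mar}]\label{thm:mar}
Let $(M,g,\sigma)$ be a closed connected spin surface and let $k\geqslant1$.
\begin{enumerate}
\item $\Lambda_{2k}(\mathbb{S}^2)^2=4\pi k$.
\item $\Lambda_{2k}^2\leqslant\Lambda_{2k-2}^2+4\pi$.
\item If $\Lambda_k$ is not attained, then $\Lambda_k^2=\Lambda_l^2+\Lambda_{k-l}(\mathbb{S}^2)^2$ for some $0\leqslant l<k$.
\item If $\Lambda_k$ is attained at $\beta$, then $U=\frac12\lambda_k(\beta)\beta e^\omega$ is critical on $M$, with $N(U)\geqslant k$ and $4\pi E(U)=\Lambda_k^2$.
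\end{enumerate}
\end{theorem}

The first three items are Theorems 1.3, 8.2 and 9.1 of~\cite{Mar}. The last one combines Proposition 4.1, Lemma 7.2 and Remark 7.1 of that paper.

\section{Auxiliary results.}\label{sec:aux}

\subsection{The Cauchy transform.}
Let $\Ca$ and $\bar\Ca$ be the convolutions with $1/(\pi z)$ and $1/(\pi\bar z)$. They invert $\db$ and $\partial$, and $\Ca^*=-\bar\Ca$. Expanding in Fourier series, we see that for distinct concentric circles
\begin{equation}\label{eq:circles}
\|\Ca(\phi\,\delta_\Gamma)\|_{\Gamma'}\leqslant2\|\phi\|_\Gamma.
\end{equation}
For a bounded, compactly supported potential $W$ on $\C$, consider the form
\[
q_W(h)\df\int_\C\left(|h|^2-W|f|^2\right),\qquad h\in L^2(\C),\quad f=\Ca(W^{1/2}h).
\]
Let $n(W)$ be the largest dimension of a subspace on which $q_W\leqslant0$. It is the number of singular values $\geqslant1$ of $W^{1/2}\Ca W^{1/2}$.

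\begin{lemma}\label{lem:cauchy}
Let $W$ be as above, let $\Gamma$ be a circle and let $\eta>0$.
\begin{enumerate}
\item The operator $W^{1/2}\Ca W^{1/2}$ has at most $2\eta^{-2}E(W)$ singular values $\geqslant\eta$. In particular, $n(W)\leqslant2E(W)$.
\item The operators $h\mapsto\Ca(W^{1/2}h)|_\Gamma$ and $\phi\mapsto W^{1/2}\Ca(\phi\,\delta_\Gamma)$, acting between $L^2(\C)$ and $L^2(\Gamma)$, have at most $C\eta^{-4}E(W)$ singular values $\geqslant\eta$. The constant $C$ is absolute.
\end{enumerate}
The same holds for $\bar\Ca$.
\end{lemma}

\begin{proof}
(1) Let $U$ be a smooth positive potential on $\mathbb{S}^2=\C\cup\{\infty\}$. A solution for $sU$ satisfies $u_1=-s\,\Ca(Uu_2)$ and $u_2=-s\,\Ca^*(Uu_1)$. The eigenspinors are complete and there are no harmonic spinors. Hence the singular values of $U^{1/2}\Ca U^{1/2}$ are the inverses of the positive eigenvalues $s$. Theorem~\ref{thm:mar}(1) gives $s_j^2\leqslant2E(U)/j$. Since $\Ca\colon L^{4/3}\to L^4$ is bounded, this inequality passes to $W$ by approximation in $L^2$.

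(2) The two operators are adjoint up to sign and complex conjugation. Call the first one $\mathcal T$. By scaling we may take $\Gamma=\Gamma_1$. The kernel of $\mathcal T^*\mathcal T$ vanishes when $y$ and $y'$ are on opposite sides of $\Gamma_1$. Otherwise its modulus is $\frac2\pi W(y)^{1/2}W(y')^{1/2}|1-\bar yy'|^{-1}$. The kernel $|1-\bar yy'|^{-2}$ defines a bounded operator on $L^2(\D)$, by Schur's test with the function $(1-|y|^2)^{-1/2}$. The inversion $y\mapsto1/y$ reduces the exterior of $\D$ to this case. Therefore $\sum_js_j(\mathcal T)^4\leqslant CE(W)$.
\end{proof}

\subsection{Localization.}
An open subset of $M$ is \emph{planar} if it is conformally equivalent, together with its spin structure, to an open subset of $\C$. Discs and bounding annuli are planar. The next lemma is a form of the IMS localization formula.

\begin{lemma}\label{lem:ims}
Let $U$ be a smooth potential on $M$, positive almost everywhere. Let $\chi_\alpha$ be finitely many smooth real functions with $\sum\chi_\alpha^2=1$, each compactly supported in a planar set. Put $w=(\sum|\db\chi_\alpha|^2)^{1/2}$, and regard $W_\alpha=(U+w)\mathbf 1_{\operatorname{supp}\chi_\alpha}$ as a potential on $\C$. Then $N(U)\leqslant\sum_\alpha n(W_\alpha)$.
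\end{lemma}

\begin{proof}
Choose $N(U)$ solutions $u^j$ for potentials $t_jU$, $0<t_j\leqslant1$, which are orthonormal for the weight $U$. The pair $(u_1^j,-u_2^j)$ is a solution for $-t_jU$, so it is orthogonal to all of them. Thus $(u_1^j)_j$ and $(u_2^j)_j$ are orthogonal families with equal norms. Consequently, every $f$ in the span of the $u_1^j$ satisfies $\db f=U^{1/2}h$ with $\int|h|^2\leqslant\int U|f|^2$.

Put $h_\alpha=(U+w)^{-1/2}\db(\chi_\alpha f)$, so that $\chi_\alpha f=\Ca(W_\alpha^{1/2}h_\alpha)$. Since $\sum\chi_\alpha\db\chi_\alpha=0$,
\[
\sum_\alpha|h_\alpha|^2=\frac{U|h|^2+w^2|f|^2}{U+w}\leqslant|h|^2+w|f|^2.
\]
Hence $\sum q_{W_\alpha}(h_\alpha)\leqslant0$. The map $f\mapsto(h_\alpha)_\alpha$ is injective, and the claim follows.
\end{proof}

\subsection{Subharmonicity.}
Let $U$ be smooth on $\overline\D$ and let $\mu=\pi^{-1}U^2\,dx\,dy$ on $\D$. For an open set $\Omega\subset\D$, let $G_\Omega(z,y)\sim-\log|z-y|$ be its Green function, and put
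\[
P_\Omega(z)\df\int_\Omega G_\Omega(z,y)\,d\mu(y).
\]
Then $P_\Omega\geqslant0$ and $\partial\db P_\Omega=-U^2/2$.

For two solutions $u$ and $v$, the form $\bar v_2u_1\,dz+\bar v_1u_2\,d\bar z$ is closed by~\eqref{eq:dirac}. Given a base point $z_0\in\overline\D$, we define a Hermitian form on solutions by
\begin{equation}\label{eq:S}
S(z)(u,v)\df\int_{z_0}^z\left(\bar v_2u_1\,dz+\bar v_1u_2\,d\bar z\right).
\end{equation}
It satisfies
\begin{equation}\label{eq:SJ}
S(Ju,Jv)=-\overline{S(u,v)}.
\end{equation}

\begin{lemma}\label{lem:sub}
Let $u$ be a solution and let $Z$ be a finite-dimensional $J$-invariant space of solutions. Then $\log|u|-P_\Omega$ and $\log|\det S|_Z|-2P_\Omega$ are subharmonic in $\Omega$, the value $-\infty$ being allowed.
\end{lemma}

The point is that the coefficient of $P_\Omega$ does not depend on $\dim Z$.

\begin{proof}
It suffices to compute at points where the functions are finite. The vector $v=(u_1,\bar u_2)$ satisfies $v^*\db v=0$ and $|\db v|=U|v|$. Differentiating the first identity gives $v^*\partial\db v=-U^2|v|^2$. Hence
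\[
\partial\db\log|v|^2=-U^2+\frac{|v|^2|\partial v|^2-|v^*\partial v|^2}{|v|^4}\geqslant-U^2.
\]

Next, let $\psi_1$ and $\psi_2$ be the row vectors of first and second components of a basis of $Z$. In this basis $\partial S=\psi_2^*\psi_1$ and $\db S=\psi_1^*\psi_2$. Put $m_{ij}=\psi_iS^{-1}\psi_j^*$. These numbers do not depend on the basis. Replacing the basis by its image under $J$ and using~\eqref{eq:SJ}, we get $m_{22}=-m_{11}\in\mathbb R$. Now $\partial\log|\det S|=m_{12}$, and so
\[
\partial\db\log|\det S|=-Um_{22}+Um_{11}-m_{11}m_{22}=(U+m_{11})^2-U^2\geqslant-U^2.\qedhere
\]
\end{proof}

\section{Dimension of spaces of solutions.}\label{sec:dim}

In this section the potential need not be critical. We show that the solutions which do not grow towards the boundary form a space of small dimension compared with the energy.

\begin{proposition}\label{prop:dim}
Let $\delta>0$, $K\geqslant1$ and $0<\rho_1<\rho_2<1$. There is $T_0$ with the following property. For every $T\geqslant T_0$ and every smooth potential $U$ on $\overline\D$ with $E(U;\D)\leqslant T$, there is $\rho\in[\rho_1,\rho_2]$ such that any finite-dimensional space $Y$ of smooth solutions on $\overline\D$ satisfying
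\begin{equation}\label{eq:doubling}
\|u\|_{\Gamma_1}\leqslant K\|u\|_{\Gamma_\rho}\qquad\text{for all }u\in Y
\end{equation}
has dimension at most $\delta T$.
\end{proposition}

\begin{proof}
In Steps 1--3, the constants $C$ and $c$ depend only on $K$, $\rho_1$ and $\rho_2$. Put
\[
I(z)\df T+\int\frac{d\mu(y)}{|z-y|}.
\]
Then $\|I\|_{L^{3/2}(\D)}\leqslant CT$. By Chebyshev's inequality and the weak type estimate for the one-dimensional maximal function, we can choose $\rho\in[\rho_1,\rho_2]$ so that, with $d(z)\df\big||z|-\rho\big|$,
\begin{equation}\label{eq:good}
\int_{\Gamma_\rho}I^{3/2}\leqslant CT^{3/2},\qquad\mu(\{d<s\})\leqslant CTs\quad\text{for all }s>0.
\end{equation}
Suppose that the conclusion fails for this choice along a sequence $T\to\infty$. We omit the index of the sequence and pass to subsequences freely.

By Lemma~\ref{lem:sub}, $\|\cdot\|_{\Gamma_1}$ is a norm on solutions. Diagonalize $\|\cdot\|_{\Gamma_\rho}^2$ with respect to this norm on $Y+JY$. The spectral subspace for $[K^{-2},\infty)$ is $J$-invariant, satisfies~\eqref{eq:doubling}, and has dimension at least $\dim Y$. So we may assume that $Y$ is $J$-invariant and $\dim Y>\delta T$. From now on $Y$ carries the norm $\|\cdot\|_{\Gamma_\rho}$.

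\medskip\noindent\emph{Step 1. On a large subspace, $S$ is close to a form of bounded rank.}
For $z\in\Gamma_\rho$ we have $G_\D(z,y)\leqslant\log(2/d(y))$. So~\eqref{eq:good} gives $2P_\D\leqslant C_1T$ on $\Gamma_\rho$. By averaging, and after increasing $C_1$, the same bound holds at some point $z_0\in\D_{\rho_1/2}$. We take $z_0$ as the base point in~\eqref{eq:S}. Note that $G_\D(\cdot,z_0)\geqslant c$ on $\Gamma_\rho$. Fix an even integer $j$ with $C_1/j\leqslant c\delta/16$, and let $m=\lfloor\delta T/8\rfloor$.

If a solution vanishes to order $i$ at $z_0$, then by~\eqref{eq:dirac} its Taylor polynomial of degree $i$ has the form $(c_1(z-z_0)^i,c_2(\bar z-\bar z_0)^i)$. Passing to a $J$-invariant subspace of codimension at most $2m$, we may therefore assume that all elements of $Y$ are $O(|z-z_0|^m)$.

By~\eqref{eq:SJ}, the spectrum of $S(z)$ is symmetric, and its $j$ largest singular values are realized on a $J$-invariant subspace $Z(z)$ of dimension $j$ spanned by eigenvectors. By~\eqref{eq:doubling}, we have $\|S-S(1)\|\leqslant K^2$ on $\Gamma_1$. Apply Lemma~\ref{lem:sub} and the maximum principle to $S-S(1)$ on $Z(1)$, and evaluate at $z_0$. This gives
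\[
j\log s_j(S(1))\leqslant j\log K^2+C_1T.
\]
Hence $s_j(S(1))\leqslant e^{cm}$ for large $T$. We replace $Y$ by the orthogonal complement of $Z(1)$. For large $T$ we now have $\dim Y\geqslant\delta T/2$, and $\|S\|\leqslant2e^{cm}$ on $\Gamma_1$.

Fix $x\in\Gamma_\rho$ and define $Z(x)$ in this new space. Since $\det S|_{Z(x)}=O(|z-z_0|^{2mj})$, the function
\[
\log|\det S|_{Z(x)}|-2P_\D+2mj\,G_\D(\cdot,z_0)
\]
extends subharmonically across $z_0$. The maximum principle yields
\[
j\log s_j(S(x))\leqslant j\log(2e^{cm})+C_1T-2mjc.
\]
By the choice of $j$, the right-hand side tends to $-\infty$. Therefore
\begin{equation}\label{eq:rank}
\sup_{x,x'\in\Gamma_\rho}s_{2j}\big(S(x')-S(x)\big)\longrightarrow0.
\end{equation}

\medskip\noindent\emph{Step 2. Pointwise bounds.}
Let $u\in Y$ have norm $1$, and let $\Omega=\D\setminus\Gamma_\rho$. The function $|u|^2e^{-2P_\Omega}$ is subharmonic in $\Omega$. Its boundary values are bounded in $L^1$ by~\eqref{eq:doubling}. Also, $G_\Omega$ is at most the Green function of $\C\setminus\Gamma_\rho$, which on each component equals
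\[
\frac12\log\left(1+\frac{(\rho^2-|z|^2)(\rho^2-|y|^2)}{\rho^2|z-y|^2}\right).
\]
Using the usual bound for the Poisson kernel and $d(y)\leqslant d(z)+|z-y|$, we get for $0<d(z)\leqslant(1-\rho_2)/2$ that
\begin{equation}\label{eq:poisson}
|u(z)|^2\leqslant\frac{C}{d(z)}\,e^{2P_\Omega(z)},\qquad P_\Omega(z)\leqslant C\int\log\left(1+\frac{d(z)}{|z-y|}\right)d\mu(y).
\end{equation}

Let $x\in\Gamma_\rho$, and let $B$ be the disc with centre $x$ and radius $s=1/I(x)$. Then $P_B(x)\leqslant sI(x)=1$. The mean of $\log(1+s/|z-y|)$ over $z\in\partial B$ is at most $Cs/|x-y|$, so the mean of $P_\Omega$ over $\partial B$ is at most $C$. The mean of $\log(1/d)$ is at most $\log(1/s)+C$. The mean value inequality for $\log|u|-P_B$ now gives $|u(x)|^2\leqslant CI(x)$.

For a subspace $Y'\subset Y$ with orthonormal basis $(u^i)$, put $b_{Y'}=\sum|u^i|^2$. Evaluation at a point has rank at most $2$, so
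\begin{equation}\label{eq:bergman}
b_{Y'}(x)\leqslant2\sup\{|u(x)|^2:u\in Y',\ \|u\|_{\Gamma_\rho}=1\}.
\end{equation}
Thus $b_Y\leqslant CI$ on $\Gamma_\rho$. By~\eqref{eq:good} and H\"older's inequality, every measurable set $X\subset\Gamma_\rho$ of length $|X|$ satisfies
\begin{equation}\label{eq:equi}
\int_Xb_Y\leqslant CT|X|^{1/3},\qquad\text{while}\quad\int_{\Gamma_\rho}b_Y=\dim Y\geqslant\frac{\delta T}2.
\end{equation}

\medskip\noindent\emph{Step 3. Choice of an arc.}
The set $\Gamma_\rho\cap\{I>\kappa T\}$ has length at most $C\kappa^{-3/2}$. Using~\eqref{eq:equi}, fix $\kappa$ so large that the integral of $b_Y$ over this set is at most $\delta T/8$.

Put $Q=8\pi(2j+1)/\delta$, and divide $\Gamma_\rho$ into arcs with lengths between $Q/T$ and $2Q/T$. Call an arc \emph{heavy} if some disc of radius $20Q/T$ centred on it has $\mu$-measure greater than $T^{-1/2}$. Discs belonging to different arcs have bounded overlap. So by~\eqref{eq:good} there are at most $CQT^{1/2}$ heavy arcs, and their total length tends to $0$. By~\eqref{eq:equi}, they contribute $o(T)$ to the integral of $b_Y$. There are at most $2\pi T/Q$ arcs in all. Hence, for large $T$, some arc $\alpha$ which is not heavy satisfies
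\begin{equation}\label{eq:arc}
\int_{\alpha'}b_Y\geqslant\frac{\delta Q}{8\pi}=2j+1,\qquad\text{where }\alpha'\df\alpha\cap\{I\leqslant\kappa T\}.
\end{equation}

\medskip\noindent\emph{Step 4. Compactness after rescaling.}
Constants may now depend on $Q$ and $\kappa$ as well. Pick $x\in\alpha'$ and put
\[
\hat u(\zeta)=T^{-1/2}u(x+\zeta/T),\qquad\hat U(\zeta)=T^{-1}U(x+\zeta/T).
\]
This rescaling preserves~\eqref{eq:dirac}, the energy, the form $dS$ and the $L^2$-norms on curves. We have $\hat U\to0$ in $L^2(\D_{20Q})$. The rescaled arcs converge smoothly to a segment $\alpha_\infty\subset\overline{\D}_{2Q}$.

Consider a sequence of unit vectors $u\in Y$. In the bound~\eqref{eq:poisson} for $P_\Omega$ on $\{|\zeta|<10Q\}$, the part of $\mu$ outside $\{|\zeta|<20Q\}$ contributes at most $CI(x)/T\leqslant C$. The remaining part has mass tending to $0$. By Jensen's inequality, the exponential of its contribution is bounded in every fixed $L^p$ for large $T$. Hence $\hat u$ is bounded in $L^1(\D_{10Q})$.

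Let $\hat P$ be the Green potential in $\D_{10Q}$ of the rescaled measure. The function $|\hat u|e^{-\hat P}$ is subharmonic, so
\begin{equation}\label{eq:local}
|\hat u|\leqslant Ce^{\hat P}\|\hat u\|_{L^1(\D_{r+Q})}\quad\text{on }\overline\D_r,\qquad r\leqslant9Q.
\end{equation}
By Jensen's inequality again, $\hat u$ is bounded in $L^8(\D_{9Q})$. Therefore $\hat U\hat u\to0$ in $L^{8/5}$, and elliptic estimates show that $\hat u$ is bounded in $W^{1,8/5}(\D_{8Q})$. A subsequence converges in $L^1(\D_{8Q})$ to a solution for the zero potential. Since $8/5>4/3$, the traces on the arcs converge in $L^2$.

The components of the limit are holomorphic and antiholomorphic respectively. In particular, the limit is zero if it vanishes on $\alpha_\infty$. Moreover, $\hat P\leqslant20Q\kappa$ on the rescaled set $\alpha'$. Thus~\eqref{eq:local} gives, for any sequence of unit vectors,
\begin{equation}\label{eq:small}
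\int_\alpha|u|^2\to0\quad\Longrightarrow\quad T^{-1}\sup_{\alpha'}|u|^2\to0.
\end{equation}

\medskip\noindent\emph{Step 5. The contradiction.}
Let $Z\subset Y$ be a $J$-invariant subspace of dimension $2j$, spanned by eigenvectors for the $2j$ largest eigenvalues of the form $\int_\alpha|u|^2$. These eigenvalues are bounded away from $0$. Otherwise~\eqref{eq:small} and~\eqref{eq:bergman} would give $\int_{\alpha'}b_{Z^\perp}\to0$ along a subsequence, and since $\int_{\alpha'}b_Z\leqslant2j$, this would contradict~\eqref{eq:arc}.

Choose an orthonormal basis $u^1,Ju^1,\ldots,u^j,Ju^j$ of $Z$. After rescaling, it converges to a basis of a $2j$-dimensional $J$-invariant space $Z_\infty$ of solutions for the zero potential. Let $S_\infty$ be the form~\eqref{eq:S} on $Z_\infty$ with base point $0$. By~\eqref{eq:rank}, it is degenerate at every point of $\alpha_\infty$.

Take a subinterval on which the rank of $S_\infty$ is constant. If $\tau$ is the unit tangent vector of $\alpha_\infty$, the derivative along this interval is
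\[
S_\infty'(u,v)=\tau\bar v_2u_1+\bar\tau\bar v_1u_2.
\]
This is a non-degenerate Hermitian form in the values of $u$ and $v$. Differentiating $S_\infty(u,v)=0$ along smooth sections of $\ker S_\infty$, we see that $S_\infty'$ vanishes on the kernel. Hence the values at $\zeta$ of the elements of $\ker S_\infty(\zeta)$ form an isotropic subspace of $\C^2$. This subspace is $J$-invariant by~\eqref{eq:SJ}. Since $J$ has no invariant line, it is zero.

It follows that $S_\infty'(u,\cdot)=0$ for every smooth section $u$ of the kernel, and then $S_\infty(u',\cdot)=0$. So $\ker S_\infty$ is a constant nonzero subspace of $Z_\infty$. Its elements vanish on an interval, hence identically. This is a contradiction.
\end{proof}

\section{Critical potentials on a disc.}\label{sec:disc}

\subsection{A one-dimensional estimate.}
For a path $F\colon[0,2\pi]\to\mathcal H$ in a Hilbert space, put
\[
\A(F)\df\im\int_0^{2\pi}(F-F(0))^*F'\,d\theta=\im\int_0^{2\pi}F^*F'\,d\theta+\im F(2\pi)^*F(0).
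\]
This quantity depends only on $F'$.

\begin{lemma}\label{lem:1d}
Let $B(\theta)\colon\mathcal K\to\mathcal H$, $0\leqslant\theta\leqslant2\pi$, be Hilbert--Schmidt operators between separable Hilbert spaces, continuous in the Hilbert--Schmidt norm. Put $\Theta=BB^*$, and let $V$ solve $V'=i\Theta V$, $V(0)=1$. On $L^2([0,2\pi];\mathcal K)$, the form $\|v\|^2-\A(F)$, where $F'=Bv$, has index at most
\[
\frac1{2\pi}\int_0^{2\pi}\tr\Theta\,d\theta+\frac14\|V(2\pi)-1\|_1.
\]
\end{lemma}

\begin{proof}
Replace $B$ by $\Pi B$, where $\Pi$ runs through finite rank projections increasing to the identity. The forms converge pointwise, and the stated bound converges by Duhamel's formula. So we may assume that $\dim\mathcal H<\infty$.

For $\eps>0$ put $\Theta_\eps=\Theta+\eps$. Then $\|v\|^2\geqslant\int F'^*\Theta_\eps^{-1}F'$. Add a constant to $F$ so that $F(2\pi)=-F(0)$. Expand $F=\sum c_iF_i$ in the antiperiodic eigenfunctions of $-iF'=t\Theta_\eps F$, orthonormal for the weight $\Theta_\eps$, with eigenvalues $t_i$. Then
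\[
\int F'^*\Theta_\eps^{-1}F'-\A(F)=\sum_i(t_i^2-t_i)|c_i|^2.
\]
Hence the index is at most the number of eigenvalues in $(0,1)$.

Let $V_t$ be the monodromy of $F'=it\Theta_\eps F$. The multiplicity of the eigenvalue $t$ is $\dim\ker(V_t+1)$. Since $-iV_t^{-1}\partial_tV_t$ is positive definite, the analytic eigenphases $\vartheta_l(t)$ of $V_t$, normalized by $\vartheta_l(0)=0$, are strictly increasing. Their sum is $t\int\tr\Theta_\eps$. The number of eigenvalues in $(0,1)$ is therefore at most
\[
\sum_l\left\lfloor\frac{\vartheta_l(1)}{2\pi}+\frac12\right\rfloor\leqslant\sum_l\frac{\vartheta_l(1)+\mathrm{dist}(\vartheta_l(1),2\pi\mathbb Z)}{2\pi}.
\]
Finally, use $\mathrm{dist}(\vartheta,2\pi\mathbb Z)\leqslant\frac\pi2|e^{i\vartheta}-1|$ and let $\eps\to0$.
\end{proof}

\subsection{The index estimate.}
The boundary term below corresponds to the infinite mass boundary condition for~\eqref{eq:dirac}.

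\begin{proposition}\label{prop:disc}
Let $U$ be critical on a neighbourhood of $\overline\D$, and let $L=\int_{\Gamma_1}U$. On the space of pairs of smooth functions $(f,h)$ on $\overline\D$ with $\db f=U^{1/2}h$, the form
\[
\int_\D\left(|h|^2-U|f|^2\right)+\frac12\|f\|_{\Gamma_1}^2
\]
has index at most $E(U;\D)+L$.
\end{proposition}

\begin{proof}
\emph{Step 1. A connection with curvature of rank one.}
Write $U=\sum_{i=1}^d|u^i|^2$. Let $\Psi_1,\Psi_2\in\C^{2d}$ be the columns of first and second components of $u^1,Ju^1,\ldots,u^d,Ju^d$. Then $|\Psi_1|^2=|\Psi_2|^2=U$. The matrix $A=\Psi_1\Psi_2^*$ satisfies $\|A\|_1=U$ and
\[
\db A=U(\Psi_1\Psi_1^*-\Psi_2\Psi_2^*)=AA^*-A^*A.
\]
For a bounded operator $\mathsf Z$ on a Hilbert space, consider the unitary connection
\begin{equation}\label{eq:connection}
\nabla=d+(\mathsf Z-1)\otimes A\,dz-(\mathsf Z^*-1)\otimes A^*\,d\bar z.
\end{equation}
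The previous identity gives
\[
[\nabla_z,\nabla_{\bar z}]=(1-\mathsf Z\mathsf Z^*)\otimes AA^*-(1-\mathsf Z^*\mathsf Z)\otimes A^*A.
\]
Let $\mathsf Z$ be the shift $\mathsf e_n\mapsto\mathsf e_{n+1}$ on $\ell^2(\mathbb Z_{\geqslant0})$, and let $\xi=\mathsf e_0\otimes\Psi_1$. Since $\mathsf Z^*\mathsf e_0=0$ and $A^*\Psi_1=U\Psi_2$, we obtain
\begin{equation}\label{eq:xi}
|\xi|^2=U,\qquad\nabla_{\bar z}\xi=0,\qquad[\nabla_z,\nabla_{\bar z}]=U\xi\xi^*.
\end{equation}
Trivialize the bundle by parallel transport along rays from the origin. In polar coordinates,
\[
\nabla_r=\partial_r,\qquad\nabla_\theta=\partial_\theta-i\Theta,\qquad\Theta(r,\theta)=\int_0^r2sU\xi\xi^*\,ds.
\]
On $\Gamma_1$ we have $\Theta=BB^*$, where $B(\theta)v=\int_0^1\sqrt{2rU}\,v\,\xi\,dr$ for $v\in L^2(0,1)$. Let $V(\theta)$ be the parallel transport along $\Gamma_1$, so that $V'=i\Theta V$. We claim that
\begin{equation}\label{eq:holonomy}
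\frac1{2\pi}\int_0^{2\pi}\tr\Theta(1,\theta)\,d\theta=E(U;\D),\qquad\|V(2\pi)-1\|_1\leqslant2L.
\end{equation}
The equality follows from $|\xi|^2=U$. For the inequality, take the bilateral shift of $\ell^2(\mathbb Z)$ in~\eqref{eq:connection}. It is unitary, so the connection is flat and has trivial holonomy around $\Gamma_1$. Removing the single matrix entry $\mathsf e_{-1}\mapsto\mathsf e_0$ turns this connection into a direct sum with $\nabla$ as a summand. The connection form changes by at most $2U|dz|$ in trace norm, and Duhamel's formula gives the claim.

\medskip\noindent\emph{Step 2. Reduction to the boundary.}
The form $\omega=f\xi\,dz$ has components $\omega_r=e^{i\theta}f\xi$ and $\omega_\theta=ir\omega_r$. Define
\[
F=\int_0^r\omega_r\,dr,\qquad\eta=\omega_\theta-\nabla_\theta F,\qquad y=h+U^{1/2}\xi^*F.
\]
By~\eqref{eq:xi},
\[
\partial_r\omega_\theta=\nabla_\theta\omega_r+2irU^{1/2}h\,\xi,\qquad\partial_r\eta=2irU^{1/2}y\,\xi.
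\]
In particular $\eta=iB(\sqrt{2r}\,y)$ on $\Gamma_1$. Integration by parts in $\theta$ gives $\im\int F^*\nabla_\theta\omega_r=\im\int\omega_r^*\nabla_\theta F$. Using this and $U^{1/2}F^*\xi=\overline{y-h}$, we find
\[
\frac d{dr}\im\int_0^{2\pi}F^*(\omega_\theta+\eta)\,d\theta=2r\int_0^{2\pi}\left(U|f|^2+|y|^2-|h|^2\right)d\theta.
\]
Thus
\begin{equation}\label{eq:stokes}
2\int_\D\left(|h|^2-U|f|^2\right)=2\int_\D|y|^2-\im\int_{\Gamma_1}F^*(\omega_\theta+\eta).
\end{equation}

\medskip\noindent\emph{Step 3. Splitting the boundary term.}
We now work on $\Gamma_1$, parametrized by $\theta\in[0,2\pi]$. Let $H$ solve $\nabla_\theta H=\omega_\theta$ with $H(0)=0$, and put $F_1=F-H$. Then $\nabla_\theta F_1=-\eta$. Since $F$ is periodic, $H(2\pi)=F_1(0)-F_1(2\pi)$. The mixed terms in $\im(F_1+H)^*\nabla_\theta(H-F_1)$ add up to $\im(F_1^*H)'$. Hence
\begin{equation}\label{eq:split}
\im\int F^*(\omega_\theta+\eta)=\im\int H^*\nabla_\theta H-\im\int F_1^*\nabla_\theta F_1+\im F_1(2\pi)^*F_1(0).
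\end{equation}

Put $v=i(B^*F_1-\sqrt{2r}\,y)$. Then $F_1'=Bv$ and $\sqrt{2r}\,y=B^*F_1+iv$. For each $\theta$ we get
\[
\int_0^12r|y|^2\,dr+\im F_1^*\nabla_\theta F_1=\|v\|_{L^2(0,1)}^2-\im F_1^*F_1'.
\]
Next, put $F_2=V^{-1}H$. Then $\im\int H^*\nabla_\theta H=\A(F_2)$, and $F_2'=B_2f$ with $B_2=ie^{i\theta}V^{-1}\xi$. Substituting into~\eqref{eq:stokes} and~\eqref{eq:split}, we arrive at
\[
2\int_\D\left(|h|^2-U|f|^2\right)+\|f\|_{\Gamma_1}^2=\big(\|v\|^2-\A(F_1)\big)+\big(\|f\|_{\Gamma_1}^2-\A(F_2)\big).
\]
Both brackets are pullbacks of forms covered by Lemma~\ref{lem:1d}. By~\eqref{eq:holonomy}, the first has index at most $E(U;\D)+L/2$. For the second, $\int\tr B_2B_2^*=L$, and so its monodromy differs from the identity by at most $L$ in trace norm. Its index is at most $L/(2\pi)+L/4\leqslant L/2$.
\end{proof}

\section{Counting eigenvalues of critical potentials.}\label{sec:count}

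\subsection{The local estimate.}

\begin{proposition}\label{prop:local}
There is an absolute constant $C_0$ with the following property. Let $\eps,\tau\in(0,\frac12)$, and let $W$ be a bounded, compactly supported potential on $\C$ which is critical on $\D$. Then
\[
n(W)\leqslant(1+\eps)E(W;\D)+C_0E(W;\C\setminus\D_{1-\tau})+C(\eps,\tau).
\]
\end{proposition}

\begin{proof}
Write $E=E(W;\D)$ and $E'=E(W;\C\setminus\D_{1-\tau})$. We use three radii $\rho<r_1<r_2$. Put $r_1=1-\tau/2$. Apply Proposition~\ref{prop:dim}, after scaling, to $\D_{r_1}$ with $\delta=\eps/2$, $K=7$ and $T=\max(T_0,E)$, to obtain $\rho\in[1-\tau,1-3\tau/4]$. By the Cauchy--Schwarz inequality, there is $r_2\in[1-\tau/4,1)$ such that $\Gamma\df\Gamma_{r_2}$ satisfies
\[
L\df\int_\Gamma W\leqslant C(E/\tau)^{1/2}.
\]
For $0\leqslant s\leqslant1$ put $q_s(h)=q_W(h)+s\|f\|_\Gamma^2$, where $f=\Ca(W^{1/2}h)$. These forms are compact perturbations of $\|h\|^2$. We write $\nu=z/|z|$.

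\medskip\noindent\emph{Step 1. The index of $q_1$.}
Split $q_1$ into the parts inside and outside $\Gamma$, giving half of the boundary term to each. The index can be computed on a dense subspace. So we may assume that $h$ is smooth and vanishes near $\Gamma$ and near the zeros of $W$ in $\overline\D_{r_2}$. Then $f$ is smooth on $\overline\D_{r_2}$. By Proposition~\ref{prop:disc}, the inner part has index at most $E+L$.

Let $\chi$ be the indicator function of $\{|z|>r_2\}$. Cauchy's formula reads
\[
\chi f=\Ca(\chi W^{1/2}h)+\tfrac12\Ca(\nu f\delta_\Gamma).
\]
Apply Lemma~\ref{lem:cauchy} to $\chi W$. On a subspace of codimension at most $CE'$ we get $\|\chi W^{1/2}f\|\leqslant\frac12\|\chi h\|+\frac12\|f\|_\Gamma$, and there the outer part is non-negative. Hence
\begin{equation}\label{eq:q1}
\ind q_1\leqslant E+L+CE'.
\end{equation}

\medskip\noindent\emph{Step 2. The eigenvalues which cross zero.}
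Let $Y_*$ be the space of $h\in\ker q_0$ with $f|_\Gamma=0$. It lies in the kernel of every $q_s$. Put $Y_s=\ker q_s\cap Y_*^\perp$. The map $h\mapsto f|_\Gamma$ is injective on each $Y_s$, and the images of different $Y_s$ are orthogonal in $L^2(\Gamma)$.

The min-max values of $q_s$ on $Y_*^\perp$ are continuous in $s$. At least $n(W)-\dim Y_*-\ind q_1$ of them vanish somewhere in $[0,1]$. Hence, for a suitable finite set of values of $s$, the direct sum $Y=Y_*\oplus\bigoplus_sY_s$ satisfies
\begin{equation}\label{eq:crossing}
n(W)\leqslant\ind q_1+\dim Y.
\end{equation}
For $h=h_*+\sum h_s\in Y$, define
\[
u_1=f,\qquad\phi=\sum_ssf_s|_\Gamma,\qquad u_2=\bar\Ca(Wu_1-\phi\,\delta_\Gamma),
\]
where $f_s=\Ca(W^{1/2}h_s)$. By orthogonality, $\|\phi\|_\Gamma\leqslant\|u_1\|_\Gamma$. The equations for the kernels give $h=-W^{1/2}u_2$. Consequently
\[
\db u_1=-Wu_2,\qquad\partial u_2=Wu_1-\phi\,\delta_\Gamma,
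\]
and $u$ is a smooth solution for $W$ in $\D_{r_2}$.

\medskip\noindent\emph{Step 3. Most of these solutions do not grow.}
Now let $\chi$ be the indicator function of $\{|z|>\rho\}$. Then
\begin{align*}
\chi u_1&=-\Ca(\chi Wu_2)+\tfrac12\Ca(\nu u_1\delta_{\Gamma_\rho}),\\
\chi u_2&=\bar\Ca(\chi Wu_1)-\bar\Ca(\phi\,\delta_\Gamma)+\tfrac12\bar\Ca(\bar\nu u_2\delta_{\Gamma_\rho}).
\end{align*}
We multiply these identities by $\chi W^{1/2}$, and we also restrict them to $\Gamma_{r_1}$ and the first one to $\Gamma$. Every resulting term which contains $W$ involves an operator from Lemma~\ref{lem:cauchy} for the potential $\chi W$. Let $Y'\subset Y$ be the subspace on which the argument of each such operator is orthogonal to its singular vectors with singular values $\geqslant1/4$. Its codimension is at most $CE'$.

Put $p=\|\chi W^{1/2}u_1\|+\|\chi W^{1/2}u_2\|$ and $b=\|u\|_{\Gamma_\rho}$. Using~\eqref{eq:circles} for the remaining terms, we obtain on $Y'$
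\[
p\leqslant\tfrac14\left(p+\|\phi\|_\Gamma+b\right),\qquad\|\phi\|_\Gamma\leqslant\|u_1\|_\Gamma\leqslant\tfrac14p+b.
\]
Thus $p\leqslant b$ and $\|\phi\|_\Gamma\leqslant2b$, and then
\[
\|u\|_{\Gamma_{r_1}}\leqslant\tfrac14p+2\|\phi\|_\Gamma+2b\leqslant7\|u\|_{\Gamma_\rho}.
\]
The map $h\mapsto u|_{\D_{r_1}}$ is injective on $Y'$. Indeed, if $u$ vanishes on $\D_{r_1}$, then $b=0$, so $p=0$ and $h=-W^{1/2}u_2=0$. By the choice of $\rho$, we conclude that $\dim Y'\leqslant\frac\eps2\max(T_0,E)$. Together with~\eqref{eq:q1} and~\eqref{eq:crossing}, this gives
\[
n(W)\leqslant E+C(E/\tau)^{1/2}+\tfrac\eps2(E+T_0)+CE'.
\]
The proposition follows from Young's inequality.
\end{proof}

\subsection{The global estimate.}
Let $g_0\in[g]$ have constant curvature $0$ or $\pm1$. Let $\varrho(x)$ be the minimum of $1$ and the injectivity radius of $g_0$ at $x$. This function is $1$-Lipschitz. We write $B(x,r)$ for geodesic discs of $g_0$, and $tB(x,r)=B(x,tr)$.

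\begin{lemma}\label{lem:cover}
For every $\eps>0$ there is $\tau\in(0,\frac12)$, depending only on $\eps$, with the following property. Let $\mu$ be a finite measure on a compact set $X\subset M$. Then there are finitely many discs $B_i=B(x_i,r_i)$, with $x_i\in X$ and $\tau\leqslant r_i/\varrho(x_i)\leqslant1/50$, such that the discs $(1+2\tau)B_i$ are disjoint and $\mu(X\setminus\bigcup B_i)\leqslant\eps\mu(X)$.
\end{lemma}

\begin{proof}
By volume comparison, there is an absolute constant $N_0$ such that, for $s\leqslant1/100$, any subset of $M$ is covered by $N_0$ finite families of discs $B(x,s\varrho(x))$ centred in it, where within each family the tripled discs are disjoint. Choose an integer $m$ with $(1-1/N_0)^m\leqslant\eps/2$, and choose $\eta$ with $1/\eta\in\mathbb N$ and $m\eta\leqslant\eps/2$. Put $s_1=1/100$, $s_{j+1}=\eta s_j/100$ and $X_1=X$.

Given $X_j$, cover it in this way at scale $s_j$, and select a family which covers at least the fraction $1/N_0$ of its measure. There is $t\in[1,2]$ such that the shells $(t+\eta)B\setminus tB$, with $B$ in this family, have total measure at most $\eta\mu(X)$. We keep the discs $tB$ and put $X_{j+1}=X_j\setminus\bigcup(t+\eta)B$.

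After $m$ steps, the uncovered part of $X$ has measure at most $\mu(X_{m+1})+m\eta\mu(X)\leqslant\eps\mu(X)$. By the choice of the scales, the discs $(t+\eta/2)B$ from all the steps are disjoint. So we may take $\tau=\min(s_m,\eta/8)$.
\end{proof}

\begin{proposition}\label{prop:global}
There is an absolute constant $C_2$, and for each $\eps>0$ there is a constant $C(\eps)$, with the following property. Let $U$ be critical on $M$. Let $X\subset M$ be a compact set whose complement is a finite, possibly empty, disjoint union of bounding annuli. Put $X^+=\bigcup_{x\in X}B(x,\varrho(x)/10)$. Then
\begin{align*}
N(U)\leqslant{}&(1+\eps)E(U;X)+C_2E(U;X^+\setminus X)\\
&+2E(U;M\setminus X^+)+C(\eps)\int_{X^+}\varrho^{-2}\,dv_{g_0}.
\end{align*}
\end{proposition}

\begin{proof}
Write $\mathcal V=\int_{X^+}\varrho^{-2}\,dv_{g_0}$. Apply Lemma~\ref{lem:cover} to the energy measure on $X$. The number of discs is at most $C(\eps)\mathcal V$.

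We build a partition of unity. Let $\vartheta_i$ be smooth, supported in $(1+2\tau)B_i$, equal to $\pi/2$ on $(1+\tau)B_i$, and such that $|d\vartheta_i|\leqslant C(\eps)/\varrho$. Put $\chi_i=\sin\vartheta_i$ and $\chi_0=\cos(\sum\vartheta_i)$. Next, cover $X$ by discs $B(y_l,\varrho(y_l)/100)$, $y_l\in X$, whose fivefold enlargements have bounded overlap. Take cut-off functions $0\leqslant\phi_l\leqslant1$ supported in these enlargements, equal to $1$ on the doubled discs, and with $|d\phi_l|\leqslant C/\varrho$. Add to them the restrictions of $\prod(1-\phi_l)$ to the components of $M\setminus X$. Normalize this collection to a family $(\eta_l)$ with $\sum\eta_l^2=1$.

Apply Lemma~\ref{lem:ims} to the functions $\chi_i$ and $\chi_0\eta_l$. The density $w$ vanishes on each $(1+\tau)B_i$ and outside $X^+$, and $E(w)\leqslant C(\eps)\mathcal V$. Hence the set $X'=X^+\setminus\bigcup B_i$ satisfies
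\begin{equation}\label{eq:leftover}
E(U+w;X')\leqslant2\eps E(U;X)+2E(U;X^+\setminus X)+C(\eps)\mathcal V.
\end{equation}
A rotationally symmetric holomorphic chart on $(1+2\tau)B_i$ maps $(1+\tau)B_i$ onto $\D$ and $B_i$ into $\D_{1-\tau/4}$. By Proposition~\ref{prop:local}, the functions $\chi_i$ contribute at most
\[
(1+\eps)E(U;X^+)+CE(U+w;X')+C(\eps)\mathcal V.
\]
The functions $\chi_0\eta_l$ vanish on $\bigcup B_i$. Their supports have bounded overlap and are disjoint outside $X^+$. By Lemma~\ref{lem:cauchy}(1), they contribute at most
\[
CE(U+w;X')+2E(U;M\setminus X^+).
\]
Add the two bounds, use~\eqref{eq:leftover}, and replace $\eps$ by a small absolute multiple of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
After multiplying the $\varphi_i$ by a common constant, we see that $U=\frac12\lambda\beta e^\omega$ is critical on $M$. Apply Proposition~\ref{prop:global} with $X=M$.
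\end{proof}

\section{Applications.}\label{sec:app}

\subsection{Conformal eigenvalues of large index.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $a_k=4\pi k-\Lambda_{2k}^2$. By Theorem~\ref{thm:mar}(2), we have $0=a_0\leqslant a_1\leqslant a_2\leqslant\ldots$

Suppose that $\Lambda_{2k}$ is not attained. Take $l<2k$ from Theorem~\ref{thm:mar}(3) and put $j=\lceil l/2\rceil$. Then $\Lambda_{2j}=\Lambda_l<\Lambda_{2k}$, so $j<k$. Moreover, $\Lambda_{2k}^2\geqslant\Lambda_{2j}^2+4\pi(k-j)$, that is, $a_k\leqslant a_j$. By monotonicity,
\begin{equation}\label{eq:flat}
a_k=a_{k-1}\quad\text{whenever }\Lambda_{2k}\text{ is not attained.}
\end{equation}

Suppose that $\Lambda_{2k}$ is attained. Theorem~\ref{thm:mar}(4) gives a critical potential $U$ with $N(U)\geqslant2k$ and $E(U)=\Lambda_{2k}^2/4\pi\leqslant k$. By Proposition~\ref{prop:global} with $X=M$ and $\eps=1/2$,
\[
2k\leqslant\frac32k+C\int_M\varrho^{-2}\,dv_{g_0}.
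\]
Hence $k\leqslant k_0\df\lceil2C\int_M\varrho^{-2}\,dv_{g_0}\rceil$. By~\eqref{eq:flat}, the sequence $(a_k)$ is constant for $k\geqslant k_0$. The theorem follows with $a=a_{k_0}=\max_ka_k$.
\end{proof}

\subsection{The size of the defect.}
Let $\gamma\geqslant2$. We recall the collar theorem~\cite[Chapter 4]{Bus}. There are at most $3\gamma-3$ simple closed geodesics of length $\ell\leqslant1$. They have disjoint collars, each conformally equivalent to a cylinder $(0,b)\times\mathbb R/\mathbb Z$ with $\pi/\ell-1\leqslant b\leqslant\pi/\ell$. On each collar, $\varrho^{-2}g_0$ is equivalent to the flat metric of the cylinder, with absolute constants. Outside the collars, $\varrho$ is bounded below by an absolute constant.

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
\emph{The upper bound.} We may assume that $a>0$. Let $k$ be the least index with $a_k=a$. By~\eqref{eq:flat}, $\Lambda_{2k}$ is attained. So there is a critical potential $U$ with $N(U)\geqslant2k$ and $a=4\pi(k-E(U))$. It suffices to prove that
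\begin{equation}\label{eq:uniform}
N(U)\leqslant2E(U)+C(\gamma+R).
\end{equation}

We remove the middle part of each bounding collar, cutting where the energy is relatively small. Fix an absolute $\eps>0$ with $\eps+2C_2\eps\leqslant1/2$. Fix also an absolute $t_0\geqslant1$ such that a disc $B(x,\varrho(x)/10)$ centred outside a subcylinder $(t,t')\times\mathbb R/\mathbb Z$ of a collar never meets $(t+t_0,t'-t_0)\times\mathbb R/\mathbb Z$.

Consider one end of a bounding collar. Let $e_i$ be the energy of $U$ on the part of the collar within flat distance $it_0$ of this end. Let $j\geqslant0$ be the least integer with
\[
e_{j+1}-e_j\leqslant\eps e_j+1.
\]
For $i<j$ we have $e_{i+1}>(1+\eps)e_i+1$. Hence $j\leqslant C\log(2+e_j)$. If $j'$ is the corresponding integer for the other end, we remove the cylinder $(jt_0,b-j't_0)\times\mathbb R/\mathbb Z$, provided that it is not empty. Doing this for every bounding collar, we obtain a set $X$.

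There are at most $6\gamma$ ends, and the sum of the numbers $e_j$ over all of them is at most $2E(U;X)$. Therefore
\begin{align*}
E(U;X^+\setminus X)&\leqslant2\eps E(U;X)+6\gamma,\\
\int_{X^+}\varrho^{-2}\,dv_{g_0}&\leqslant C(\gamma+R)+C\sum_{\text{ends}}\log(2+e_j).
\end{align*}
Proposition~\ref{prop:global} gives
\[
N(U)\leqslant\tfrac32E(U;X)+2E(U;M\setminus X^+)+C(\gamma+R)+C\sum_{\text{ends}}\log(2+e_j).
\]
Since $C\log(2+e)\leqslant e/4+C'$, the last term is at most $\frac12E(U;X)+6C'\gamma$. This proves~\eqref{eq:uniform}.

\medskip\noindent\emph{The lower bound.} For any smooth positive potential $U$, the number $N(U)=2k$ is even and $\Lambda_{2k}^2\leqslant4\pi E(U)$. Hence
\begin{equation}\label{eq:test}
a\geqslant2\pi N(U)-4\pi E(U).
\end{equation}
Let $b_c$ be the lengths of the non-bounding collars, and let $z=t+iy$ be the flat coordinate on each of them. Choose $U$ with $U\geqslant\frac12$ in these coordinates and $4\pi E(U)\leqslant\sum b_c+1$.

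On a non-bounding collar, $\sqrt{dz}$ is single-valued. Extend the sections $\sin(j\pi t/b_c)\sqrt{dz}$, $1\leqslant j\leqslant b_c/\pi$, by zero. The form $\int(U^{-1}|\db f|^2-U|f|^2)$ is non-positive on their span. On the other hand, expansion in eigenspinors shows that a subspace on which this form is non-positive has dimension at most $N(U)+h^0$. Here $h^0\leqslant\gamma$ is the dimension of the space of holomorphic sections of the spin line bundle. Thus $N(U)\geqslant\sum b_c/\pi-4\gamma$, and~\eqref{eq:test} gives
\[
a\geqslant\sum b_c-8\pi\gamma-1\geqslant R-C\gamma.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:genus}
The term $C\gamma$ in the upper bound is needed even when $R=0$. Consider closed hyperbolic spin surfaces whose systoles tend to infinity. By the trace formula for the Dirac operator~\cite{BS}, the number of eigenvalues in $(0,\lambda]$ per unit area tends to
\[
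\frac1{2\pi}\int_0^\lambda r\coth(\pi r)\,dr>\frac\lambda{2\pi^2}.
\]
Taking $\lambda=1/(2\pi)$ in~\eqref{eq:test}, we get $a\geqslant(\gamma-1)/\pi$ once the systole is large enough.
\end{remark}

\end{document}
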